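\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
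\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dlog}{\operatorname{dlog}}

\title[An $\fsl_3$ symmetry of Feigin-Odesskii leaves]
{An $\fsl_3$ symmetry of the cohomology of elliptic Feigin-Odesskii symplectic leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an action of $\fsl_3$ on the cohomology of the symplectic leaves of Feigin-Odesskii brackets over an elliptic curve $E$. The result holds for all semisimple groups and parabolic subgroups, and for all leaves that are closed in their Harder-Narasimhan stratum. It is the elliptic counterpart of the curious Lefschetz theorem for positroid varieties. As a consequence, each weight graded piece of the cohomology of such a leaf is a sum of Tate twists of symmetric powers of $H^1(E)$, and the mixed Hodge polynomial is Schur positive in three variables. The action comes from a general theorem on log Calabi-Yau symplectic varieties, analogous to Verbitsky's theorem for compact hyperk\"ahler manifolds.
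\end{abstract}

\maketitle

\section{Introduction}

Feigin-Odesskii brackets are Poisson structures on moduli spaces of filtered bundles over a curve of arithmetic genus one \cite{FO,Po}. The basic examples live on the Grassmannian $G(k,n)$, viewed as a space of extensions
\begin{equation}\label{eq:ext}
0\to \OO^k\to V\to \xi\to 0
\end{equation}
of a fixed simple bundle $\xi$ of degree $n$. A symplectic leaf is obtained by fixing the isomorphism class of $V$. Hua and Polishchuk \cite{HP} proved that for a Kodaira cycle, and a line bundle $\xi$ of degree one on each component, the torus orbits of leaves are the open positroid varieties. The cohomology of these varieties is of Tate type and has a hidden $\fsl_2$ symmetry, the \emph{curious Lefschetz property} \cite{HRV,LS}. In the work of Galashin and Lam \cite{GL} it accounts for the $q,t$-symmetry of the rational Catalan numbers.

The leaves over a smooth elliptic curve $E$ are thus elliptic analogues of positroid varieties, and one would like to understand their topology. Much less is known here. The leaves in projective space are described in \cite{CKS} when $\xi$ is a line bundle, and the low degree cohomology of the open leaf is used by Pym and Schedler \cite{PS} to study deformations. The curious Lefschetz property fails already for the complement of a smooth plane cubic, whose cohomology is $\Q\oplus H^1(E)(-1)$.

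We show that over $E$ the algebra $\fsl_2$ is replaced by $\fsl_3$; the three-dimensional space above is the standard representation. Let $U$ be a leaf of dimension $2g>0$ which is closed in its Harder-Narasimhan stratum. For \eqref{eq:ext} this holds whenever $V$ is a direct sum of stable bundles. We prove that the symplectic form defines a class $\om$ of weight $3$ in $H^2(U)$, and that multiplications by $\om$ and $\bar\om$ belong to two $\fsl_2$-triples which generate a copy of $\fsl_3$, defined over $\Q$, acting on $\gr^WH^*(U)$ (see Theorem \ref{thm:main}). It follows that
\[
\gr^W_wH^m(U,\Q)\cong\bigoplus_{r+2j=w}\big(\Sym^rH^1(E,\Q)(-j)\big)^{\oplus c_{m,r,j}}
\]
for some multiplicities $c_{m,r,j}$, and that the mixed Hodge numbers of $U$ have an $S_3$ symmetry (see Corollary \ref{cor:schur}). We do not compute the multiplicities. The hypothesis on $U$ cannot be dropped (see Example \ref{ex:small}).

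The action is not special to moduli of bundles. It exists for every log Calabi-Yau symplectic variety whose symplectic class is of the above kind (see Theorem \ref{thm:sl3}). If the logarithmic $2$-form is unique up to scale, we obtain a trichotomy: the variety is projective, or its cohomology is an $\fsl_3$-module built from one elliptic curve, or it has the curious Lefschetz property (see Theorem \ref{thm:tri}).

The closest earlier work is that of Harder \cite{Ha}. For varieties having a log symplectic compactification with simple normal crossings, he proved the Lefschetz theorem for the Hodge filtration, which gives each of our two $\fsl_2$-triples separately. He deduced the curious Lefschetz property when the symplectic class has type $(2,2)$. For type $(2,1)$ he obtained bounds on Hodge numbers, and gave examples related to Feigin-Odesskii brackets. The new algebraic point here is the Serre relation between the two triples. In the compact case the symplectic $\fsl_2$ is due to Fujiki \cite{Fu}, and larger algebras were found by Verbitsky \cite{Ve} and Looijenga-Lunts \cite{LL} using hyperk\"ahler metrics. We use no metric. The new geometric point is that the leaves, whose closures are in general very singular, have log symplectic orbifold compactifications with residues coming from $E$.

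Section \ref{sec:FO} recalls the brackets and their leaves. In Section \ref{sec:boundary} we determine the behavior of the symplectic form at the boundary of a leaf. Section \ref{sec:compact} constructs the compactifications, and Section \ref{sec:sl3} proves the main theorems. Section \ref{sec:appl} contains consequences and examples. All varieties are over $\C$.

\section{Feigin-Odesskii Poisson varieties}\label{sec:FO}

\subsection{The bracket and its leaves}

Let $E$ be an elliptic curve. A trivialization of its canonical bundle gives $H^1(\OO_E)\cong\C$, hence a translation invariant $1$-form $dw$ on $\Pic(E)$. We write $\Pic(E)$ additively.

Let $G$ be a connected semisimple group and $P$ a parabolic subgroup with Levi quotient $L$. Let $\fg,\fp,\fl$ be their Lie algebras and $\fn$ the nilradical of $\fp$. Given a $P$-bundle on $E$, we use the same letters for the associated vector bundles. The Killing form $\kappa$ identifies $\fg/\fp$ with $\fn^*$. Fix an $L$-bundle $\cL$, and let $\Bun_P^\cL$ be the smooth stack of $P$-bundles whose induced $L$-bundle is isomorphic to $\cL$.

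\begin{definition}
A \emph{Feigin-Odesskii (FO) variety} is a nonempty open substack $\cX\subset\Bun_P^\cL$ which is a proper Deligne-Mumford stack with projective coarse space $X$.
\end{definition}

The unipotent radical of $P$, twisted by $\cL$, is an iterated extension of vector bundles. Hence $\Bun_P^\cL$ is dominated by an affine space. So $X$ is unirational with quotient singularities, and
\begin{equation}\label{eq:H2}
H^2(X,\OO_X)=0.
\end{equation}
At a point $x\in\cX$ let $\partial:H^0(\fg/\fp)\to H^1(\fp)$ be the connecting map. By Serre duality,
\[
T_x=\ker\big(H^1(\fp)\to H^1(\fl)\big)=\operatorname{im}\big(H^1(\fn)\to H^1(\fp)\big),
\qquad T_x^*=\partial^{-1}(T_x).
\]
The FO bracket is the map $\Pi=\partial:T_x^*\to T_x$. It is a Poisson structure; see \cite{FO,Ba} and \cite[Example 4.11]{Sa}.

\begin{lem}\label{lem:leaves}
The forgetful map $\rho:\cX\to\Bun_G$ is smooth, and $\ker d\rho=\operatorname{im}\Pi$. For $a\in H^0(\fg)$, its image $\bar a\in H^0(\fg/\fp)$ lies in $T_x^*$ and satisfies $\langle\bar a,v\rangle=\kappa(a,d\rho(v))$.
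\end{lem}

\begin{proof}
The differential $d\rho$ is induced by $H^1(\fp)\to H^1(\fg)$, whose kernel is the image of $\partial$. This gives $\ker d\rho=\operatorname{im}\Pi$. We have $\partial\bar a=0$, and the pairing is computed by lifting $v$ to $H^1(\fn)$. So the transpose of $d\rho$ is $a\mapsto\bar a$. Its kernel $H^0(\fp)$ vanishes because $x$ has a finite automorphism group.
\end{proof}

Thus a symplectic leaf $\cU$ is a connected component of the locus where the $G$-bundle has a given isomorphism class. It is a smooth locally closed substack, with an algebraic symplectic form $\Om$ determined by $\iota_{\Pi(\beta)}\Om=\beta|_\cU$.

\begin{example}\label{ex:grass}
Let $\xi$ be a stable bundle of rank $r$ and degree $n>k$. Take $G=\mathrm{PGL}_{k+r}$ and let $\cL$ be given by $\OO^k\oplus\xi$. Then $\Bun_P^\cL=[\Ext^1(\xi,\OO^k)/\mathrm{GL}_k]$ contains $G(k,n)$ as an open substack. Up to a constant, $\Pi$ is the bracket of \cite[Sec.\ 2.2]{HP}. The case $k=1$ gives the brackets $q_{n,r}$ on $\P^{n-1}$.
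\end{example}

\subsection{Harder-Narasimhan strata}

We recall some facts from \cite[Sections 7, 8, 10]{AB}. A $G$-bundle has a canonical reduction to a parabolic subgroup $Q$, with semistable Levi bundle. Its Harder-Narasimhan (HN) type is a dominant rational cocharacter, and is upper semicontinuous in families. Since $\rho$ is smooth, the points of a given type form a smooth locally closed substack of $\cX$ of codimension $h^1(\fg/\mathfrak q)$. There are finitely many such strata.

\begin{definition}
A leaf is \emph{HN-closed} if it is closed in the HN stratum containing it.
\end{definition}

In Example \ref{ex:grass}, the leaf of $V$ is HN-closed if $V$ is a direct sum of stable bundles. Indeed, the HN filtration splits on $E$, and a polystable bundle has no semistable specialization other than itself. A general semistable bundle on $E$ is polystable, so this covers the general leaf in every stratum.

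\section{The symplectic form near the boundary of a leaf}\label{sec:boundary}

\subsection{A contracting vector field}

\begin{lem}\label{lem:chart}
Every $x\in\cX$ is the center of an analytic chart $N$, a polydisc in a vector space on which $\C^*$ acts diagonally with nonnegative weights, with the following properties. Let $S\subset N$ be the fixed locus, $\pr:N\to S$ the projection, and $\eps$ the vector field generating the action.
\begin{enumerate}
\item $S$ is the locus with the HN type of $x$. All other points of $N$ have smaller type.
\item For $y\in N$ and $0<|t|\le1$ there is an isomorphism $\lambda(t)$ from the $G$-bundle at $y$ to the one at $ty$, holomorphic in $(t,y)$ and meromorphic at $t=0$. The adjoint bundle on $N\times E$ has a filtration preserved by $\lambda(t)$. Its graded pieces are pulled back from bundles $\fg_j$ on $S\times E$, $j\in\Z$, and $\lambda(t)$ acts on $\fg_j$ as $t^j$.
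\item Put $\psi=\sum_j j\det\fg_j:S\to\Pic(E)$. Then $\eps=\Pi(\beta)$ for a holomorphic $1$-form $\beta$ on $N$ whose pullback to $S$ is $\pm\psi^*dw$. The sign depends only on conventions.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be the $G$-bundle at $x$. The nilradical of $\mathfrak q$ is filtered by semistable bundles of positive slope, which have no $H^1$. So $V$ reduces to a Levi subgroup of $Q$. Let $\lambda$ be a cocharacter of its center which is a negative multiple of the HN type. Then $\fg=\bigoplus\fg_j$, where $\fg_j$ has $\lambda$-weight $j$ and is semistable, with slope of sign opposite to $j$. In particular $H^1(\fg_j)=0$ for $j<0$.

Choose spaces $M_j$ of Dolbeault representatives for $H^1(\fg_j)$ and put $M=\bigoplus_{j\ge0}M_j$. The operators $\bar\partial+a$, $a\in M$, define the Kuranishi family of $V$, which is versal at $0$. The gauge transformations $\lambda(t)$ act on this family, with weight $j$ on $M_j$. Since $\rho$ is smooth, a chart at $x$ is identified with a polydisc $N\subset M\times\C^b$ in such a way that the family of $G$-bundles is pulled back from $M$. We let $\C^*$ act trivially on $\C^b$.

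The operator $\bar\partial+a$ preserves $\bigoplus_{i\ge j}\fg_i$, and its action on the graded pieces depends only on the component of $a$ in $M_0$. This proves (2). By openness of semistability, $S$ lies in the stratum of $x$ when $N$ is small. Both are smooth of codimension $\sum_{j>0}\dim M_j$, so (1) follows.

The action lifts $\eps$ to a $G$-invariant vector field on the universal $G$-bundle over $N\times E$. Its component normal to the universal $P$-subbundle is a section $\beta$ of $\fg/\fp$ over $N\times E$. Local lifts of $\eps$ tangent to the $P$-subbundle differ from this field by local lifts of $\beta$ to $\fg$. So, after fixing the sign of $\beta$, the Kodaira-Spencer class of $\eps_y$ in $H^1(\fp)$ is $\partial\beta_y$. Hence $\beta_y\in T_y^*$ and $\Pi(\beta)=\eps$. For $y\in S$ the lifted field is the infinitesimal automorphism $\dot\lambda\in H^0(\fg)$. By Lemma \ref{lem:leaves}, for $v\in T_yS$,
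\[
\pm\langle\beta,v\rangle=\kappa(\dot\lambda,d\rho(v))
=\sum_j j\operatorname{tr}\big(\ad d\rho(v)|_{\fg_j}\big)=d\psi(v).\qedhere
\]
\end{proof}

From now on we normalize $dw$ so that the sign in (3) is $+$.

\begin{lem}\label{lem:form}
There is a closed holomorphic $2$-form $B$ on $N$, with zero pullback to $S$, such that for every leaf $\cU$ the form $\Om-B$ on $\cU\cap N$ is invariant under $0<|t|\le1$. For the action map $\mu(t,y)=ty$, where $y\in\cU\cap N$, one has
\begin{equation}\label{eq:action}
\mu^*\Om=\dlog t\wedge(\psi\circ\pr)^*dw+(\Om-B)+\mu^*B.
\end{equation}
\end{lem}

\begin{proof}
The field $\eps$ is tangent to the leaves, so the maps $y\mapsto ty$ preserve each connected component of $\cU\cap N$. Write $\beta=\sum_{j\ge0}\beta_j$, with $\beta_j$ of weight $j$. Then $\beta_0=(\psi\circ\pr)^*dw$, which is closed. Skew-symmetry of $\Pi$ gives $\iota_\eps\beta=0$. Hence $\iota_\eps\beta_j=0$ and $\iota_\eps d\beta_j=j\beta_j$. Put
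\[
B=d\int_0^1t^*(\beta-\beta_0)\,\frac{dt}{t}=\sum_{j>0}\frac{d\beta_j}{j}.
\]
Its weights are positive, so it pulls back to zero on $S$. On $\cU\cap N$ we get $\iota_\eps(\Om-B)=\beta_0$, so the Lie derivative of $\Om-B$ along $\eps$ vanishes. This gives the invariance and \eqref{eq:action}.
\end{proof}

\subsection{Volumes}

For the rest of this section $\cU$ is an HN-closed leaf of dimension $2g>0$. Volumes are taken with respect to $\Om^g\wedge\bar\Om^g$.

\begin{prop}\label{prop:volume}
Let $x\notin\cU$ be a point of the closure of $\cU$. If the chart $N$ at $x$ is small enough, every connected component of $\cU\cap N$ has infinite volume.
\end{prop}

\begin{proof}
On $\cU\cap N$ we have $(\Om-B)^g=F\,\Om^g$, where $F-1$ is a linear combination of the holomorphic functions $\langle B^i,\Pi^i\rangle$, $1\le i\le g$, on $N$. The leaf through $x$ lies in $S$, and $B$ pulls back to zero on $S$. So $F(x)=1$, and we may assume $1/2\le|F|\le2$. It therefore suffices to use the volume defined by $\Om-B$.

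Let $O$ be a component. The sets $tO$, $0<t\le1$, decrease as $t\to0$, and all have the same positive volume. Their intersection lies in $\cU\cap S$. This is empty, since $\cU$ is HN-closed and so lies in a different stratum from $x$. Hence the volume is infinite.
\end{proof}

\subsection{Residues}

Let $T=\Delta\times T_0$, where $\Delta$ is a disc with coordinate $u$ and $T_0$ is a polydisc, identified with $\{u=0\}$. Let $\cA,\cA'$ be vector bundles on $T\times E$, identified over $u\ne0$ by an isomorphism meromorphic along $u=0$. For $\tau\in T_0$, restrict them to $\Delta\times\{\tau\}\times E$, choose $m\gg0$, and put
\[
\delta(\cA,\cA')(\tau)=\det(\cA/u^m\cA')-\det(\cA'/u^m\cA')\in\Pic(E).
\]
Here the quotients are regarded as coherent sheaves on $E$. The result is independent of $m$, is additive for compatible filtrations, and satisfies $\delta(\cA,\cA'')=\delta(\cA,\cA')+\delta(\cA',\cA'')$. By generic flatness of the $u$-adic graded pieces of $\cA/u^m\cA'$, the map $\delta$ is holomorphic on a dense open subset of $T_0$. For the same reason it is a rational map when the data come from algebraic bundles and a divisor $T_0$ in a smooth variety.

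The next proof uses a modification procedure in the spirit of Langton \cite{La}. Let $\cA_0$ be the constant family on $T\times E$ given by the adjoint bundle at a point of $\cU$.

\begin{prop}\label{prop:residue}
Let $\phi:T\to\cX$ be a holomorphic map sending $\{u\neq0\}$ to $\cU$. Suppose that $\phi^*\fg$ and $\cA_0$ are identified as above, and put $\delta=\delta(\phi^*\fg,\cA_0)$. Then
\[
\phi^*\Om-\dlog u\wedge\delta^*dw
\]
is holomorphic near some point of $T_0$.
\end{prop}

\begin{proof}
We may shrink $T$ around any point of $T_0$, so we assume that the HN type is constant along $T_0$. We use induction on this type.

Suppose that it is the type of $\cU$. Then $\phi(T)\subset\cU$, so $\phi^*\Om$ is holomorphic, and we must show that $\delta$ is constant. The family $\phi^*\fg$ is locally constant, so the identification is a meromorphic family $\gamma(u,\tau)$ of automorphisms of a fixed bundle on $E$. Filter this bundle by the powers of the radical of its endomorphism algebra. The associated graded sheaf has the form $\bigoplus W_i\otimes F_i$, where the $F_i$ are coherent sheaves and endomorphisms act only on the vector spaces $W_i$. Up to sign, $\delta=\sum_i\operatorname{ord}_u(\det\gamma|_{W_i})\det F_i$, which is constant.

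Otherwise take the chart $N$ at a point of $\phi(T_0)$. Then $\phi(T_0)\subset S$ and $\cU\cap S=\emptyset$. Let $y_i$ be the coordinates of positive weights $j_i$, and put
\[
\nu=\min_i\operatorname{ord}_u(y_i\circ\phi)/j_i\in\Q_{>0}.
\]
The substitution $u=v^e$ multiplies $\delta$ by $e$, and $\dlog u=e\dlog v$. So it does not affect the assertion, and we may assume $\nu\in\Z$. For a large constant $c$, and after shrinking $T$, the formula $\phi'=(cu^\nu)^{-1}\cdot\phi$ defines a holomorphic map $T\to N$. It sends $\{u\ne0\}$ to $\cU$, and a general point of $T_0$ to $N\setminus S$, where the type is smaller.

We identify $\phi'^*\fg$ with $\phi^*\fg$ by $\lambda(cu^\nu)$, and let $\delta'=\delta(\phi'^*\fg,\cA_0)$. Lemma \ref{lem:chart}(2) gives
\[
\delta=\delta'+\nu\,\psi\circ\phi|_{T_0}.
\]
On the other hand, \eqref{eq:action} gives, modulo holomorphic forms,
\[
\phi^*\Om\equiv\phi'^*\Om+\nu\dlog u\wedge(\psi\circ\phi|_{T_0})^*dw.
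\]
The assertion for $\phi$ now follows from the one for $\phi'$.
\end{proof}

\begin{cor}\label{cor:residue}
Let $\Gamma$ be a prime divisor on a normal projective variety birational to the coarse space of $\cU$. Then $\Om$ has at most a logarithmic pole at the general point of $\Gamma$. There are a smooth projective variety $\Gamma'$, a generically finite surjection $\Gamma'\to\Gamma$ and a morphism $\delta:\Gamma'\to\Pic(E)$ such that the residue of $\Om$ pulls back to a rational multiple of $\delta^*dw$.
\end{cor}

\begin{proof}
After a finite extension of the function field, the generic point lifts to $\cU$ and the $G$-bundle over it becomes constant. By properness of $\cX$, after a further finite extension the map to $\cX$ extends over a discrete valuation ring lying above $\Gamma$. Spread these data out and apply Proposition \ref{prop:residue} at a general point of the resulting divisor. The conclusion holds at its generic point because the data are algebraic. Finally, a form which becomes logarithmic on a finite cover is logarithmic, and pullback multiplies the residue by the ramification index.
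\end{proof}

\section{Compactifications of log Calabi-Yau symplectic varieties}\label{sec:compact}

\subsection{Definition and examples}

\begin{definition}\label{def:lcy}
Let $U$ be an irreducible quasi-projective variety of dimension $2g>0$ with quotient singularities, and $\Om$ an algebraic symplectic form on its smooth locus. We call $(U,\Om)$ \emph{log Calabi-Yau} if
\begin{enumerate}
\item $\Om$ has at most a logarithmic pole along every prime divisor on every normal birational model of $U$;
\item $U$ has a normal projective compactification $Y_0$ such that every analytic neighborhood of every point of $Y_0\setminus U$ meets $U$ in a set of infinite volume.
\end{enumerate}
\end{definition}

We use the terminology of \cite{KM} for singularities of pairs. The next two examples are not needed for FO leaves, but show the scope of the definition.

\begin{example}\label{ex:lcy}
(a) Let $Y_0$ be a projective manifold with a generically nondegenerate Poisson structure, whose degeneracy divisor $D$ makes $(Y_0,D)$ log canonical. Then $Y_0\setminus D$ is log Calabi-Yau. Condition (2) is clear. Condition (1) holds because logarithmic forms on a log canonical pair extend to logarithmic forms on a resolution \cite[Theorem 1.5]{GKKP}.

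(b) Let $U$ be smooth and affine, of log Kodaira dimension zero, and let $\Om$ be logarithmic at infinity. Choose a normal crossings compactification whose boundary $D$ is the support of an ample divisor. Then $K+D$ is $\Q$-linearly equivalent to a klt adjoint divisor with big boundary, so it has a good minimal model \cite{BCHM}. The minimal model program contracts the effective divisor $\operatorname{div}(\Om^g)+D$ and does not change $U$. The complement of the affine set $U$ in the minimal model is a divisor, and $\Om^g$ has a pole along each of its components. So (2) holds.
\end{example}

\subsection{Orbifold normal crossings models}

\begin{thm}\label{thm:orbifold}
Let $(U,\Om)$ be log Calabi-Yau. There is a projective compactification $Y$ of $U$ dominating $Y_0$, such that $D=Y\setminus U$ is a divisor with normal components and the following holds. Locally analytically, $(Y,D)$ is the quotient of a smooth normal crossings pair by a finite group acting freely in codimension one, and $\Om$ pulls back to a nondegenerate logarithmic $2$-form.
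\end{thm}

\begin{proof}
{\bf Step 1}. The volume near a point of $Y_0$ is infinite exactly when the point lies in the center of a divisor along which $\Om^g$ has a pole. Hence $\operatorname{div}(\Om^g)=-D_0$, where $D_0$ is the sum of the prime divisors in $Y_0\setminus U$. The pair $(Y_0,D_0)$ is log canonical, and its non-klt locus is $Y_0\setminus U$.

A log canonical pair has a projective crepant $\Q$-factorial dlt modification in which all exceptional divisors have coefficient one \cite[Section 1.4]{Ko}. Take such a modification of $(Y_0,D_0)$. It is an isomorphism over $U$, which is klt and $\Q$-factorial. We improve it as in \cite{Sv}. By \cite{BCHM}, running the minimal model program for $K$ over $Y_0$ gives a crepant pair $(Y_1,D_1)$, with $Y_1$ klt and $\Q$-factorial, such that $K_{Y_1}\sim-D_1$ is nef over $Y_0$. Every fiber over $Y_0\setminus U$ meets the non-klt locus $D_1$. It is connected and contains no curve of positive degree on $D_1$, so it lies in $D_1$. Thus $Y_1\setminus D_1=U$.

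Let $(Y,D)$ be a $\Q$-factorial dlt modification of $(Y_1,D_1)$. Since $D_1$ is $\Q$-Cartier, its preimage is a divisor. So $Y\setminus D=U$ and $\operatorname{div}(\Om^g)=-D$. It remains to describe $(Y,D)$ near a point $y\in D$.

\medskip\noindent
{\bf Step 2}. Let $D_1,\dots,D_r$ now denote the components of $D$ through $y$. Near $y$, extract roots of local equations of their Cartier multiples and normalize. We get a finite cover $Y'\to Y$, \'etale in codimension one, on which the preimage of $D_i$ is a reduced Cartier divisor $D_i'=\{z_i=0\}$. By purity the cover is \'etale over the smooth locus of $Y$. So $(Y',D')$ is dlt and each $(Y',D_i')$ is plt \cite[Proposition 5.20]{KM}. The open set $Y'\setminus D'$ has quotient singularities.

Work near a point $y'$ above $y$. By adjunction $D_i'$ is normal and klt. The intersections $D_i'\cap D_j'$ are normal, and $(Y',D')$ has normal crossings at their generic points \cite[Theorem 4.16]{Ko}. As $D_i'$ is Cartier, $Y'$ is smooth at the smooth points of $D_i'$. Hence the normal crossings locus of $(Y',D')$ contains $D_i'$ outside a subset of codimension at least two in $D_i'$. On this locus $\Om$ is a nondegenerate logarithmic form.

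\medskip\noindent
{\bf Step 3}. We construct a vector field transversal to $D_i'$. Let $\alpha$ be the residue of $\Om$ along $D_i'$. It is a closed logarithmic $1$-form, so its residue $b_j$ along $D_i'\cap D_j'$ is constant. The closed form $\alpha-\sum_{j\ne i}b_j\dlog z_j$ is regular on the smooth locus of $D_i'$. Since $D_i'$ is klt, it extends to a resolution $\pi$ of $D_i'$ \cite[Theorem 1.4]{GKKP}. Klt singularities are rational, so $R^1\pi_*\Z=0$ by the exponential sequence. Therefore this form equals $dh$ for a holomorphic function $h$ on $D_i'$ near $y'$.

Extend $h$ to $Y'$, and define a logarithmic vector field $v$ on the normal crossings locus by
\[
\iota_v\Om=dh+\sum_{j\ne i}b_j\dlog z_j.
\]
Along $D_i'$ the right side equals $\iota_{z_i\partial/\partial z_i}\Om$ as a section of the logarithmic cotangent bundle. So $v-z_i\partial/\partial z_i$ is $z_i$ times a logarithmic vector field. Hence $w_i=v/z_i$ is holomorphic, and by normality it extends to a derivation of $\OO_{Y'}$ near $y'$. It satisfies $w_i(z_i)\equiv1\pmod{z_i}$, and $w_i(z_j)\equiv0\pmod{z_j}$ for $j\ne i$.

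\medskip\noindent
{\bf Step 4}. The matrix $(w_i(z_j))$ is invertible at $y'$, so we can arrange that it is the identity. The flows of $w_1,\dots,w_r$, applied in turn, give an isomorphism of germs $Y'\cong\C^r\times Z$, with the $z_i$ as coordinates on $\C^r$. This is the usual argument behind Poisson splitting theorems; compare \cite{Ka}. Translation in $\C^r$ moves $y'$ off $D'$, so $y'$ is a quotient singularity. Its smooth cover, \'etale in codimension one, has the form $\C^r\times\widetilde Z$, and $D'$ pulls back to the coordinate hyperplanes.

The composite $\C^r\times\widetilde Z\to Y$ is \'etale in codimension one with smooth source. It is thus the universal cover over the smooth locus of the germ of $Y$, and so is Galois. The pullback of $\Om$ is logarithmic and nondegenerate in codimension one, hence everywhere.
\end{proof}

\section{The action of $\fsl_3$}\label{sec:sl3}

\subsection{Two Lefschetz triples}

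Let $(U,\Om)$ be log Calabi-Yau, and let $(Y,D)$ be as in Theorem \ref{thm:orbifold}. Write $\Om_Y^p$ and $\Om_Y^p(\log D)$ for the sheaves of invariant forms in the smooth charts. Deligne's description of the mixed Hodge structure \cite{De} holds for such pairs \cite[Section 1]{St}. We need the following facts.
\begin{itemize}
\item $\gr_F^pH^m(U,\C)=H^{m-p}(Y,\Om_Y^p(\log D))$, compatibly with products. In particular, $F^pH^p(U,\C)$ is the space of logarithmic $p$-forms.
\item $W_2H^2(U)$ is the image of $H^2(Y)$. A logarithmic $2$-form whose residues have no poles lies in $W_3$, and the residues embed $\gr_3^WH^2(U)$ in $\bigoplus_iH^1(D_i)(-1)$.
\end{itemize}
Put
\[
H=\gr^WH^*(U,\C)=\bigoplus H^{m;p,q},
\]
where $H^{m;p,q}$ is the part of degree $m$ and Hodge type $(p,q)$. It vanishes unless $0\le p,q\le m$. Complex conjugation is an antilinear ring automorphism of $H$ exchanging $p$ and $q$. Deligne's splitting $H^m(U,\C)=\bigoplus I^{p,q}$ is multiplicative, so it gives ring isomorphisms
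\begin{equation}\label{eq:rings}
H\cong H^*(U,\C)\cong\bigoplus_{p,j}H^j(Y,\Om_Y^p(\log D)).
\end{equation}

\begin{definition}
We say that $(U,\Om)$ is \emph{elliptic} if $\Om\in W_3H^2(U,\C)$ and its image $\om\in H^{2;2,1}$ in $\gr_3^W$ satisfies $\om^g\ne0$.
\end{definition}

Let $e_1,e_2$ be the operators of multiplication by $\om,\bar\om$ on $H$. Let $h_1,h_2$ act on $H^{m;p,q}$ by $p-g$ and $q-g$.

\begin{thm}\label{thm:sl3}
If $(U,\Om)$ is elliptic, there is a unique action of $\fsl_3(\C)$ on $H$ in which the matrices $E_{i3}$ and $E_{ii}-E_{33}$ act as $e_i$ and $h_i$, for $i=1,2$. It preserves the grading by $3m-2p-2q$.
\end{thm}

\begin{proof}
{\bf Step 1}. Let $\Om'$ be the component of $\Om$ in $I^{2,1}$. It is a logarithmic $2$-form corresponding to $\om$ under \eqref{eq:rings}. Its $g$-th power is a nonzero section of the trivial bundle $\Om_Y^{2g}(\log D)$, so $\Om'$ is nondegenerate. Let $\sigma$ be the inverse logarithmic bivector. With the appropriate sign, multiplication by $\Om'$, the operator $p-g$ and the contraction $\iota_\sigma$ form an $\OO_Y$-linear $\fsl_2$-triple on $\bigoplus_p\Om_Y^p(\log D)$. Passing to cohomology, as in \cite{Fu,Ha}, we get a triple $(e_1,h_1,f_1)$ on $H$.

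The third member of an $\fsl_2$-triple is determined by the first two. Since $e_1$ is homogeneous of degree $(2;2,1)$, it follows that $f_1$ is homogeneous of degree $(-2;-2,-1)$. Conjugation gives a triple $(e_2,h_2,f_2)$, where $e_2$ and $f_2$ have degrees $(2;1,2)$ and $(-2;-1,-2)$.

\medskip\noindent
{\bf Step 2}. We claim that
\begin{equation}\label{eq:serre}
[e_2,[e_2,f_1]]=0.
\end{equation}
Compute the right side of \eqref{eq:rings} by the Dolbeault algebra of the orbifold $Y$, with coefficients in logarithmic forms. On this supercommutative algebra, $\iota_\sigma$ is locally a sum of products of two contractions with logarithmic vector fields, and these are odd derivations. So for even elements $a,b$ the double commutator $[a,[b,\iota_\sigma]]$ is an operator of multiplication.

It follows that the left side of \eqref{eq:serre} is multiplication by its value on $1\in H$. This value has degree
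\[
2\cdot(2;1,2)+(-2;-2,-1)=(2;0,3).
\]
Since $H^{2;0,3}=0$, the claim follows.

\medskip\noindent
{\bf Step 3}. Consider $\End(H)$ as a finite-dimensional module over the second triple. The vector $f_1$ has weight $-1$ and is killed by $(\ad e_2)^2$. So it is a lowest weight vector in a two-dimensional submodule, and $[f_2,f_1]=0$. Clearly $[e_1,e_2]=0$. Thus for $i\ne j$ the operator $e_j$ is a highest weight vector of weight $1$ for the $i$-th triple, and $f_j$ is a lowest weight vector of weight $-1$. Hence
\[
(\ad f_i)^2e_j=(\ad e_i)^2f_j=0\qquad(i\ne j).
\]
These are all the Chevalley-Serre relations of type $A_2$ for the triples $(e_1,h_1,f_1)$ and $(f_2,-h_2,e_2)$. They give the required action, with $E_{3i}$ acting as $f_i$. Uniqueness follows from that of the $f_i$. The last assertion follows from the degrees found in Step 1.
\end{proof}

\subsection{Rationality}

Let $\fa\subset\gr_3^WH^2(U,\C)$ be the plane spanned by $\om$ and $\bar\om$. If it is defined over $\Q$, then $\fa_\Q\cong H^1(E,\Q)(-1)$ for an elliptic curve $E$, unique up to isogeny.

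\begin{thm}\label{thm:rational}
Suppose that $(U,\Om)$ is elliptic and $\fa$ is defined over $\Q$. Then the subalgebra $\fsl_3\subset\End(H)$ is defined over $\Q$, and every $\gr_w^WH^m(U,\Q)$ is a direct sum of Hodge structures $\Sym^rH^1(E,\Q)(-j)$ with $r+2j=w$.
\end{thm}

\begin{proof}
Identify $\fa$ with the span of $e_1,e_2$. It is the nilradical of a maximal parabolic subalgebra of $\fsl_3$. The Levi subalgebra is $\fgl_2=\fs\oplus\C z$, where $\fs\cong\fsl_2$ and $z=h_1+h_2$. The operator $z=p+q-2g$ is rational, and the adjoint action identifies $\fgl_2$ with $\fgl(\fa)$.

Let $\fc$ and $\mathfrak m$ be the centralizer and the normalizer of $\fa$ in the algebra of endomorphisms of $H$ commuting with $z$. Both are defined over $\Q$. In a nontrivial irreducible $\fsl_3$-module, the $\fa$-invariants form the top eigenspace of $z$, and the top eigenvalue is positive. Applying this to $\End(H)$ shows that $\fc=\End_{\fsl_3}(H)$. Since $\fgl_2\cong\fgl(\fa)$, we have $\mathfrak m=\fgl_2\oplus\fc$. Therefore $\fs$ is the derived algebra of the centralizer of $\fc$ in $\mathfrak m$. So $\fs$ is defined over $\Q$, and $\fs_\Q\cong\fsl(\fa_\Q)$.

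Every nonzero $e\in\fa_\Q$ belongs to a triple $(e,h,f)$ in $\fsl_3$ with $h$ a rational element of $\fgl_2$. By uniqueness $f$ is rational. These elements generate $\fsl_3$ together with $\fgl_2$, which proves the first assertion.

The algebra $\fs_\Q$ preserves the weight and the grading $3m-2p-2q$, so it acts on $\gr_w^WH^m(U,\Q)$. This space is thus a sum of modules $\Sym^r\fa_\Q$. The operator $p-q$ is the element $h_1-h_2$ of $\fs$, and its adjoint action on $\fa$ is also $p-q$. Hence each summand is a Hodge substructure isomorphic to a Tate twist of $\Sym^r\fa_\Q$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $U$ be the coarse space of an HN-closed leaf of dimension $2g>0$ in an FO variety over $E$. Then $(U,\Om)$ is log Calabi-Yau and elliptic, the plane $\fa$ is defined over $\Q$, and $\fa_\Q\cong H^1(E,\Q)(-1)$. Consequently the conclusions of Theorems \ref{thm:orbifold}, \ref{thm:sl3} and \ref{thm:rational} hold for $U$, with the given curve $E$.
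\end{thm}

\begin{proof}
{\bf Step 1}. The stabilizers act symplectically on charts of the leaf, so they contain no reflections. Thus $U$ has quotient singularities and $\Om$ is symplectic on its smooth locus. Condition (1) of Definition \ref{def:lcy} is part of Corollary \ref{cor:residue}.

Let $Y_0$ be the normalization of the closure of $U$ in $X$. Let $y\in Y_0\setminus U$ lie over $x$, and let $O$ be a neighborhood of $y$. The map $Y_0\to X$ is finite. So the preimage of a small neighborhood of $x$ is a disjoint union of open sets, one of which contains $y$ and lies in $O$. Hence, for a small chart $N$ at $x$, some component of $\cU\cap N$ maps into $O$, with fibers of bounded cardinality. By Proposition \ref{prop:volume}, $O$ has infinite volume. So $(U,\Om)$ is log Calabi-Yau, and we may choose $(Y,D)$ with a morphism $Y\to X$.

\medskip\noindent
{\bf Step 2}. By Corollary \ref{cor:residue} the residues of $\Om$ along the $D_i$ have no poles. So $\Om\in W_3$, and $\Om=\Om'+\eta$ with $\Om'\in I^{2,1}$ and $\eta\in I^{2,0}=H^0(Y,\Om_Y^2)$. We show that $\eta\wedge\Om^{g-1}=0$.

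The bivector $\sigma=\Om^{-1}$ is holomorphic in the charts of $Y$, and $Y\to X$ is a Poisson map. Let $\ell\in H^1(Y,\Om_Y^1)$ be the pullback of the class of an ample line bundle on $X$, with transition functions $s_{ij}$. Then $\ell^{2g}\ne0$, as $Y\to X$ is generically finite onto its image. The class $\iota_\sigma(\ell^2)\in H^2(Y,\OO_Y)$ is represented, up to a constant, by the cocycle $\{\log s_{ij},\log s_{jk}\}$. It is pulled back from $X$, so it vanishes by \eqref{eq:H2}. Since $\iota_\sigma$ has order two and $\iota_\sigma\ell=0$, we get
\[
\iota_\sigma(\ell^{2g})=\binom{2g}{2}\,\iota_\sigma(\ell^2)\,\ell^{2g-2}=0.
\]
The function $\iota_\sigma\eta$ is constant. As $\ell^{2g}$ has top holomorphic degree,
\[
(\iota_\sigma\eta)\,\ell^{2g}=\pm\,\eta\wedge\iota_\sigma(\ell^{2g})=0.
\]
So $\iota_\sigma\eta=0$, which is equivalent to $\eta\wedge\Om^{g-1}=0$.

The forms $\eta^j\wedge\Om'^{\,g-j}$ lie in the distinct summands $I^{2g,g-j}$. Expanding $\eta\wedge\Om^{g-1}=0$ shows that they vanish for $j\ge1$. Hence $\Om'^{\,g}=\Om^g\ne0$, and $(U,\Om)$ is elliptic.

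\medskip\noindent
{\bf Step 3}. Let $\Gamma_i'\to D_i$ be the covers of Corollary \ref{cor:residue}. Residues followed by pullbacks give an injective morphism of rational Hodge structures
\[
\gr_3^WH^2(U,\Q)\to\bigoplus_iH^1(\Gamma_i',\Q)(-1).
\]
By that corollary, the image of $\om$ is a multiple of the image of $dw$ under a morphism of rational Hodge structures from $H^1(E,\Q)(-1)$ to the same target. The latter morphism is injective, since $\om\ne0$. Its complexified image is spanned by the images of $\om$ and $\bar\om$. This proves the assertion about $\fa$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Mixed Hodge polynomials}

Let $E_c(U;x,y)$ be the Hodge-Deligne polynomial of the compactly supported cohomology of $U$.

\begin{cor}\label{cor:schur}
Let $(U,\Om)$ be elliptic of dimension $2g$, for instance an HN-closed FO leaf.
\begin{enumerate}
\item Each coefficient of a power of $s$ in
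\[
\sum_{m,p,q}\dim H^{m;p,q}\;s^{3m-2p-2q}\,x^{p-g}y^{q-g}
\]
is a nonnegative integral combination of Schur polynomials in $x,\ y,\ (xy)^{-1}$.
\item The function $(xy)^{-g}E_c(U;x,y)$ is symmetric in $x,\ y,\ (xy)^{-1}$.
\item The subring generated by $\om,\bar\om$ is $\C[\om,\bar\om]/(\om,\bar\om)^{g+1}$. It is the $\fsl_3$-submodule $\Sym^g\C^3$ generated by $1$.
\end{enumerate}
\end{cor}

\begin{proof}
The weights of $(h_1,h_2)$ on $\C^3$ are $(1,0)$, $(0,1)$, $(-1,-1)$. So (1) follows from Theorem \ref{thm:sl3}. Setting $s=-1$ and using Poincar\'e duality gives (2). The vector $1$ spans the weight zero part of $H$, so it is killed by $f_1,f_2$ and $\fs$. Its weight for $(h_1,h_2)$ is $(-g,-g)$, which gives (3).
\end{proof}

\begin{rmk}
Over a finite field, the numbers of points of the leaves in Example \ref{ex:grass} are Hall numbers, up to orders of automorphism groups. The presentation of the elliptic Hall algebra by Burban and Schiffmann \cite{BS} is symmetric in three parameters: the two Frobenius eigenvalues and the inverse of their product. Part (2) is the Hodge-theoretic form of this symmetry, and Theorem \ref{thm:main} realizes it as the action of a Weyl group on cohomology.
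\end{rmk}

\subsection{A trichotomy}

The next theorem applies to the varieties of Example \ref{ex:lcy}, where no curve is given in advance.

\begin{thm}\label{thm:tri}
Let $(U,\Om)$ be log Calabi-Yau, and assume that every logarithmic $2$-form on $U$ is a multiple of $\Om$. Then exactly one of the following holds.
\begin{enumerate}
\item $U$ is projective.
\item $U$ is elliptic. Then $\gr^WH^*(U)$ is an $\fsl_3$-module, and there is an elliptic curve $E$ such that it is a sum of Tate twists of symmetric powers of $H^1(E)$.
\item $H^*(U)$ is of Tate type, and $\Om^j:\gr^W_{2g-2j}H^m(U,\C)\to\gr^W_{2g+2j}H^{m+2j}(U,\C)$ is an isomorphism for all $m$ and all $j\ge0$.
\end{enumerate}
\end{thm}

\begin{proof}
The line $F^2H^2(U,\C)$ equals $I^{2,r}$ for a unique $r\in\{0,1,2\}$. Cases (1), (2), (3) force $r=0,1,2$ respectively, so they exclude each other. If $r=0$, then $\Om$ is holomorphic on $Y$, so $D=\emptyset$. If $r=1$, then $0\ne\Om^g\in I^{2g,g}$ and $\fa=\gr_3^WH^2(U,\C)$. So Theorems \ref{thm:sl3} and \ref{thm:rational} apply.

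For $r=2$ we repeat the argument of \cite{Ha} on the orbifold $Y$. As in Step 1 of the proof of Theorem \ref{thm:sl3}, multiplication by $\Om$ belongs to an $\fsl_2$-triple with neutral element $p-g$. It now has degree $(2;2,2)$. So the finite set of pairs $(a,b)=(p-g,q-g)$ occurring in $H$ is stable under $(a,b)\mapsto(-a,b-2a)$, as well as under $(a,b)\mapsto(b,a)$. The square of their composite adds $2(a-b)$ to both coordinates. Hence $a=b$, and (3) follows.
\end{proof}

\subsection{Examples}

In both examples $\xi$ is a line bundle of degree $n$, which embeds $E$ in $\P^{n-1}=\P\Ext^1(\xi,\OO)$.

\begin{example}\label{ex:small}
Let $k=1$; see \cite{CKS} for the leaves. For $n=3$ the open leaf is $\P^2\setminus E$, and $H=\langle\om,\bar\om,1\rangle$ is the standard representation. For $n=4$ a general leaf is the complement of $E$ in a smooth quadric. It has one more class, of degree $(2;1,1)$, which spans a trivial representation.

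Now let $C$ be one of the four quadric cones containing $E$, with vertex $v$. The leaf $C\setminus(E\cup\{v\})$ corresponds to a nonsplit self-extension of a square root of $\xi$. It is not HN-closed, since $v$ corresponds to the split one. Removing $v$ from the affine surface $C\setminus E$ creates a class of degree $(3;2,2)$. A triple $(e_1,h_1,f_1)$ would then force $H^{1;0,1}\ne0$, which is impossible for a smooth rational surface. So Theorem \ref{thm:main} fails for this leaf.
\end{example}

\begin{example}
Let $k=2$ and $n=4$. The bundle $V$ in \eqref{eq:ext} has slope $4/3$, so it is unstable exactly when it has a nonzero map to some $\OO(p)$. This happens exactly when the corresponding line in $\P^3$ passes through $p\in E$. So the open leaf $U\subset G(2,4)$, the elliptic analogue of the top positroid variety, consists of the lines that miss $E$.

The pairs formed by a point of $E$ and a line through it make up a $\P^2$-bundle over $E$. It maps bijectively onto $G(2,4)\setminus U$ except over the surface $\Sym^2E$ of secants, whose preimage is $E\times E$. Put $e=(1-x)(1-y)$ and $t=xy$. Then
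\begin{align*}
E_c(U;x,y)&=(t^2+1)(t^2+t+1)-e(t^2+t+1)+e^2-e(t+1)\\
&=t^4+(x+y)t^2+x^2+xy+y^2.
\end{align*}
This is $t^2$ times the complete symmetric polynomial of degree two in $x^{-1},y^{-1},xy$. It is precisely the contribution of the submodule $\Sym^2\C^3$ of Corollary \ref{cor:schur}(3).
\end{example}

\end{document}
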